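\documentclass{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage{hyperref}

\title[Mahler's method over quasimodular forms]{Mahler's method over the field of quasimodular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rk}[theo]{Remark}
\newtheorem{nt}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\overline{\mathbb{Q}}}
\newcommand{\Mb}{\overline{\mathbb{M}}}
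\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\E}{\bm{E}}
\newcommand{\X}{\bm{X}}
\newcommand{\x}{\bm{x}}
\newcommand{\g}{\bm{\gamma}}
\newcommand{\bb}{\bm{\beta}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\tr}{\operatorname{tr.deg}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Diag}{\operatorname{Diag}}

\begin{document}

\begin{abstract}
We consider linear Mahler systems whose coefficients are rational functions of $z$ and of quasimodular forms of arbitrary level. We prove that evaluation at a regular point lowers the transcendence degree by at most one. The point may be algebraic or transcendental, complex or $p$-adic. At algebraic points we deduce a lifting theorem: every algebraic relation between the values comes from a relation between the functions. The case of the trivial system is Nesterenko's theorem on Eisenstein series, which thus receives a proof by Mahler's method, using neither Ramanujan's differential equations nor a criterion for algebraic independence. As an application, we prove the algebraic independence of values of some theta and Lambert series with automatic coefficients.
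\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $f_1(z),\ldots,f_n(z)$ be power series with algebraic coefficients, and let $\alpha\neq0$ be a point where they converge. The algebraic relations between $z$ and the $f_i(z)$ yield relations between $\alpha$ and the $f_i(\alpha)$. One further relation can be forced by the choice of $\alpha$, for instance by taking it algebraic. Transcendence theory seeks to prove that nothing else happens.

For series that live on the unit disk, there are two model results. The first concerns a vector $Y=(f_1,\ldots,f_n)^*$ (the star denotes the transpose) satisfying
\begin{equation}\label{eq:sys}
Y(z)=A(z)Y(z^q),
\end{equation}
where $q\geq2$ is an integer and $A\in\GL_n(\A(z))$. Nishioka \cite{Nish} proved that, at a regular algebraic point $\alpha$, the transcendence degree of the $f_i(\alpha)$ over $\Q$ equals that of the $f_i(z)$ over $\A(z)$. The second concerns the Eisenstein series $\E=(E_2,E_4,E_6)$, written in the variable $z=e^{2i\pi\tau}$. Nesterenko \cite{Nes} proved that
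\begin{equation}\label{eq:nes}
\tr_\Q(\alpha,\E(\alpha))\geq3\qquad\text{whenever } 0<|\alpha|<1 \, .
\end{equation}
This implies the algebraic independence of $\pi$, $e^\pi$ and $\Gamma(1/4)$.

The equations studied here mix these two settings. Let $\mathcal{Q}\subset\A[[z]]$ be the $\A$-algebra generated by $E_2$ and by the holomorphic modular forms of integral weight on the groups $\Gamma_1(N)$, $N\geq1$, whose Fourier coefficients are algebraic. We set
$$\M=\Frac(\mathcal{Q})\qquad\text{and}\qquad\F=\M(z)\, .$$
A \emph{modular Mahler system} is a system \eqref{eq:sys} with $A\in\GL_n(\F)$. The coordinates of its solutions in $\A[[z]]^n$ will be called \emph{modular Mahler functions}.

Throughout the paper, $p$ is a prime or $\infty$, with $\C_\infty=\C$. We fix an embedding of $\A$ into $\C_p$, and $\D$ is the open unit disk of $\C_p$. Modular Mahler functions are meromorphic on $\D$ (Proposition~\ref{prop:mod}).

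\begin{defi}
A non-zero point $\alpha\in\D$ is \emph{regular} for a modular Mahler system if $A$ is holomorphic and invertible at $\alpha^{q^k}$ for every $k\geq0$.
\end{defi}

Iterating \eqref{eq:sys} shows that $Y$ is holomorphic at every regular point.

For equations with rational coefficients, the method that Mahler introduced in \cite{Mah29} is now very well developed. Philippon \cite{Phil} and Adamczewski and Faverjon \cite{AF17} refined Nishioka's theorem into a lifting theorem, the analog of the theorem of Beukers \cite{Beu} for $E$-functions. In several variables, a lifting theorem was proved by Adamczewski and Faverjon \cite{AF26} and put in optimal form by Brechler \cite{Bre}. Values at different algebraic points are treated in \cite{AFdis}. For transcendental points, see Amou \cite{Amou} and Philippon \cite{PhilK}. The $K$-functions of \cite{PhilK} provide a common framework for the Eisenstein series and for certain Mahler functions.

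In 1969, Mahler \cite{MahSch} asked for an extension of his method to implicit equations, with the modular invariant $J$ in view. The difficulty is that, for $m=q^k$, the degree of $J(z^m)$ over $\Q(J(z))$ grows like $m$. This is too fast for the known results on implicit equations, such as \cite{Nish82}. Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP} proved the transcendence of $J(\alpha)$ for algebraic $\alpha$ by using all the points $\alpha^2,\alpha^3,\alpha^4,\ldots$, and Nesterenko used all the derivatives at $\alpha$. Neither resource is available for a modular Mahler function: its equation only relates $\alpha$ to the sparse sequence $\alpha^{q^k}$, and in general it satisfies no algebraic differential equation.

Our main result is the following.

\begin{theo}[Main Theorem]\label{thm:main}
Let $(f_1,\ldots,f_n)^*\in\A[[z]]^n$ be a solution of a modular Mahler system, and let $\alpha\in\D$ be any regular point. Then
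$$\tr_\Q\bigl(\alpha,\E(\alpha),f_1(\alpha),\ldots,f_n(\alpha)\bigr)\geq3+\tr_\F(f_1,\ldots,f_n)\, .$$
\end{theo}

The field $\F$ has transcendence degree $4$ over $\Q$, so this bound is the best possible one. It gives an exact formula as soon as the one permitted relation has been used.

\begin{coro}\label{coro:eq}
In Theorem~\ref{thm:main}, assume that $\alpha$ or $J(\alpha)$ is algebraic. Then
$$\tr_{\Q(\alpha,\E(\alpha))}\bigl(f_1(\alpha),\ldots,f_n(\alpha)\bigr)=\tr_\F(f_1,\ldots,f_n)\, .$$
\end{coro}

If $\alpha\neq0$ is algebraic, every element of $\M$ is holomorphic at $\alpha$ (Lemma~\ref{lem:values}). The values of these elements form a field $\M_\alpha$, which contains $\A(\E(\alpha))$. Over this field we can describe all the relations.

\begin{theo}[Lifting Theorem]\label{thm:lift}
In Theorem~\ref{thm:main}, assume that $\alpha$ is algebraic. Let $P\in\M_\alpha[X_1,\ldots,X_n]$ be a homogeneous polynomial vanishing at $(f_1(\alpha),\ldots,f_n(\alpha))$. Then there is a homogeneous polynomial $Q$, with coefficients in $\M[z]$, such that $Q(f_1,\ldots,f_n)=0$ and such that evaluating the coefficients of $Q$ at $\alpha$ gives $P$.

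In particular, if the $f_i$ are linearly independent over $\F$, then the $f_i(\alpha)$ are linearly independent over $\M_\alpha$, hence over $\A$.
\end{theo}

Here is an application. Let $v_2$ be the $2$-adic valuation, let $\chi$ be the non-trivial character modulo $4$, and let $\varepsilon_j=\chi(j/2^{v_2(j)})$ be the paperfolding sequence. We set
$$\Lambda(z)=\sum_{j\geq1}\varepsilon_j\frac{z^j}{1-z^j}\qquad\text{and}\qquad\Theta_\lambda(z)=\sum_{j\geq1}\lambda^{v_2(j)}z^{j^2}\, .$$

\begin{theo}\label{thm:ex}
Let $\alpha\in\D\setminus\{0\}$ be such that $\alpha$ or $J(\alpha)$ is algebraic. Then $\Lambda(\alpha)$ and the numbers $\Theta_\lambda(\alpha)$, where $\lambda$ runs through the roots of unity other than $1$, are algebraically independent over $\Q(\alpha,\E(\alpha))$.
\end{theo}

Thus, for every integer $b\geq2$, the sum of the $b^{-j^2}$ over the integers $j\geq1$ with $v_2(j)$ even is transcendental. Taking $\alpha=e^{-2\pi}$, we find that the five numbers
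$$\pi,\quad e^\pi,\quad\Gamma(1/4),\quad\sum_{j\geq1}\frac{\varepsilon_j}{e^{2\pi j}-1},\quad\sum_{j\geq1}(-1)^{v_2(j)}e^{-2\pi j^2}$$
are algebraically independent. To our knowledge, the transcendence of each of these three sums is new.

Let us describe the proof of Theorem~\ref{thm:main}. For $m=q^k$, we let the auxiliary function involve all the twists $\phi(\zeta z)$ of the relevant forms $\phi$, where $\zeta^m=1$. These twists generate a field of large degree $R$. This multiplies the number of conditions by $R$, but it also multiplies the number of unknowns by $R$, so the degree which obstructed Mahler's method cancels. If the theorem fails, the pigeonhole principle then gives a non-zero power series in $z^m$, of degree about $m^{2/3}$ in our functions, which vanishes at $\alpha$. On the other hand, consecutive powers of $\alpha^m$ are so far apart that the first term of this series dominates all the others, provided that its order at $0$ is not too large. This last point follows from the next result, which requires no condition on the degrees of the equations.

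\begin{theo}[Multiplicity estimate]\label{thm:mult}
Let $\g=(\gamma_1,\ldots,\gamma_N)\in\A[[z]]^N$, with $\gamma_1=z$, have algebraically independent coordinates. Assume that each $\gamma_i(z)$ is algebraic over $\A(\g(z^q))$. Then there is a constant $c$ such that
$$\ord P(\g(z))\leq(2+\deg P)^c$$
for every non-zero $P\in\A[X_1,\ldots,X_N]$.
\end{theo}

Sharper estimates are known for linear equations \cite[Chapter~4]{Nishbook} and for some non-linear ones \cite{Top}, but any polynomial bound suffices here. The idea of playing the slow growth of Fourier coefficients against the number of zeros comes from \cite{BDGP,Nes,PhilK}. Inequality \eqref{eq:nes} is not assumed: it is recovered along the way.

Our argument is limited to one variable and one point. It does not extend the multivariate theorems of \cite{AF26,Bre} to modular coefficients, and it says nothing about values at multiplicatively independent points.

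\section{Definitions and basic properties of quasimodular forms}

\subsection{Basic definitions}

\begin{nt}
We write $\ord$ for the $z$-adic valuation, and $\sigma$ for the substitution $g(z)\mapsto g(z^q)$. The order of a vector is the least order of its coordinates. The \emph{house} of an algebraic number is the largest modulus of its complex conjugates. A meromorphic function on $\D$ is a quotient of two power series converging on $\D$.
\end{nt}

\begin{defi}
A \emph{form} of weight $w$ and level $N$ is a series $\phi=\sum_iE_2^ig_i$, where $g_i$ is a holomorphic modular form of weight $w-2i$ on $\Gamma_1(N)$ with algebraic coefficients. Given a triple $\bm U=(U_2,U_4,U_6)$, a \emph{homogeneous equation of weight $w$ over $\bm U$} is an equation
$$T^e+a_1(\bm U)T^{e-1}+\cdots+a_e(\bm U)=0,$$
where $a_j$ is a polynomial over $\A$ which is homogeneous of weight $jw$ when $U_i$ has weight $i$.
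\end{defi}

The proofs of Theorems~\ref{thm:main} and~\ref{thm:lift} use only the following classical facts about forms.

\begin{prop}\label{prop:forms}
Let $\phi$ be a form of weight $w$ and level $N$.
\begin{enumerate}
\item The series $z,E_2,E_4,E_6$ are algebraically independent over $\A$.
\item The coefficients of $\phi$ lie in a number field and have a common denominator. Their houses grow at most polynomially.
\item If $\zeta^m=1$ and $d$ divides $m$, then $\phi(\zeta z^d)$ is a form of weight $w$ and level $Nm^3$.
\item Every sum of forms of level $N$ is integral over $\A[\E]$, of degree at most $N^2$.
\item Both $\phi(z)$ and $\phi(z^q)$ satisfy homogeneous equations of weight $w$ over $\E(z)$, and $\phi(z)$ satisfies one over $\E(z^q)$.
\end{enumerate}
\end{prop}

\begin{proof}
The first point is a theorem of Mahler \cite{MahDiff}. The second holds because each space of modular forms on $\Gamma_1(N)$ has a basis in $\Z[[z]]$ (see \cite[Section~12.3]{DI}), and because Fourier coefficients of modular forms grow polynomially.

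Let $g$ be modular on $\Gamma_1(N)$ and let $a\in\Z$. Conjugating matrices shows that $g(\tau+a/m)$ is modular on $\Gamma_1(Nm^2)$, so that $g(d\tau+a/m)$ is modular on $\Gamma_1(Nm^3)$. The same computation applies to $E_2(\tau)-3/(\pi\operatorname{Im}\tau)$, which transforms with weight $2$. It shows that $dE_2(d\tau+a/m)-E_2(\tau)$ is a holomorphic modular form on $\Gamma_1(m^3)$. This gives (3).

Now let $\psi=\sum_lE_2^{i_l}g_l$, where the $g_l$ are modular forms on a subgroup $G$ of finite index in $\SL_2(\Z)$. Then $\psi$ is a root of
$$\prod_{M\in G\backslash\SL_2(\Z)}\Bigl(T-\sum_lE_2^{i_l}\,(g_l|M)\Bigr),$$
where $M$ acts on each $g_l$ in its own weight. The coefficients of this polynomial lie in $\C[\E]$, and the equation is homogeneous if all the terms of $\psi$ have the same weight. The index of $\Gamma_1(N)$ is at most $N^2$. Moreover, $\phi(\tau)$, $\phi(q\tau)$ and $\phi(\tau/q)$ all have the above shape, the last one with $G=\Gamma(Nq)$. This proves (4) and (5) with complex coefficients. Applying an $\A$-linear projection $\C\to\A$ to these identities of power series makes the coefficients algebraic.
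\end{proof}

It follows that $\sigma(\M)\subseteq\M$, that $\M$ is algebraic over $\A(\E(z^{q^k}))$ for every $k\geq0$, and that $z$ is transcendental over $\M$.

\subsection{Twists and sections}\label{sec:twists}

We fix a finite set $\mathcal G$ of forms containing $E_2,E_4,E_6$, and a number field $\K$ containing their coefficients. Let $k\geq1$ and $m=q^k$. The letter $c$ denotes positive integers which do not depend on $k$ and may change from line to line.

Let $\mathcal T_k$ be the set of monomials $(\zeta z)^{q^j}$, with $\zeta^m=1$ and $0\leq j\leq k$. Joining $y$ to $y^q$ makes $\mathcal T_k$ a tree of diameter at most $2k$, which contains $z$ and $z^m$. Substituting vertices into the identities of Proposition~\ref{prop:forms}(5) gives the following property.

\begin{quote}
$(*)$ If $y$ and $y'$ are equal or adjacent vertices, and if $\phi\in\mathcal G$ has weight $w$, then $\phi(y')$ satisfies a homogeneous equation of weight $w$ over $\E(y)$. This equation belongs to a finite list which does not depend on $k$.
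\end{quote}

We let $e$ be the largest degree of the equations in this list.

\begin{defi}
A \emph{twist} is a series $\phi(y)$ with $\phi\in\mathcal G$ and $y\in\mathcal T_k$. A \emph{section} is a series
$$\frac1m\sum_{\zeta^m=1}\zeta^{-a}\phi\bigl((\zeta z)^{q^j}\bigr),\qquad\phi\in\mathcal G,\quad0\leq j\leq k,\quad0\leq a<m\, .$$
We let $\M_k$ be the field generated over $\A$ by the twists, and $R_k=[\M_k:\A(\E)]$.
\end{defi}

The section above is the part of $\phi(z^{q^j})$ whose exponents are congruent to $a$ modulo $m$, so it lies in $\K[[z]]$. Twists and sections span the same $\A$-vector space. In the next lemma, it is essential that the same number $R_k$ appears in (2) and in (3).

\begin{lem}\label{lem:sections}
The following properties hold.
\begin{enumerate}
\item We have $R_k\leq m^c$.
\item For every $D\geq1$, there are $R_k\binom{D+3}{3}$ series, linearly independent over $\A$, each of which is a product of at most $D+ck$ sections.
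\item For every $\alpha\in\D$, the values at $\alpha$ of the sections generate an extension of $\K(\E(\alpha))$ of degree at most $R_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N$ be a common level for $\mathcal G$. Some linear combination of twists is a primitive element of $\M_k$ over $\A(\E)$. Points (3) and (4) of Proposition~\ref{prop:forms} give $R_k\leq(Nm^3)^2$.

List the vertices of $\mathcal T_k$, starting from $z$, so that each new vertex is adjacent to an earlier one. Adjoin the twists to $\A(\E)$ one at a time in this order. By $(*)$, each step has degree at most $e$. At most $\log_2R_k$ steps are non-trivial. Hence $\M_k$ has a basis over $\A(\E)$ made of products of at most $e\log_2R_k\leq ck$ twists. Multiplying this basis by the monomials of degree at most $D$ in $E_2,E_4,E_6$, we get $R_k\binom{D+3}3$ linearly independent series. They lie in the span of the products of at most $D+ck$ sections, which proves (2).

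Let $s$ be a $\K$-linear combination of sections. It lies in $\M_k$ and is integral over the polynomial ring $\A[\E]$. Its minimal equation is therefore monic over $\A[\E]$, of degree at most $R_k$. Since $s\in\K[[z]]$, a $\K$-linear projection $\A\to\K$ turns it into a monic equation over $\K[\E]$. Thus $s(\alpha)$ has degree at most $R_k$ over $\K(\E(\alpha))$, and (3) follows from the primitive element theorem.
\end{proof}

\section{Main functional properties of modular Mahler functions}

\subsection{Arithmetic properties of the coefficients}

We set $\ell(\nu)=\lceil\log(\nu+3)\rceil^2$.

\begin{defi}
A series $\sum g_\nu z^\nu$ is \emph{moderate} if its coefficients lie in a number field and if there is an integer $\delta\geq2$ such that, for all $\nu$, the number $\delta^{\ell(\nu)}g_\nu$ is an algebraic integer and $g_\nu$ has house at most $\delta^{\ell(\nu)}$.
\end{defi}

Moderate series converge on $\D$, and the elements of $\mathcal Q[z]$ are moderate. The next result adapts a factorization due to Dumas \cite{Dumas}.

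\begin{prop}\label{prop:mod}
Let $Y=(f_1,\ldots,f_n)^*\in\A[[z]]^n$ be a solution of a modular Mahler system. There is a moderate series $\Pi$, with $\Pi(0)=1$, such that every $\Pi f_i$ is moderate. In particular, the $f_i$ are meromorphic on $\D$.
\end{prop}

\begin{proof}
Write $A=C/(z^sa)$, where $z^sa$ and the entries of $C$ lie in $\mathcal Q[z]$, and where $a$ is a power series with $a(0)=1$. We set $\Pi(z)=\prod_{j\geq0}a(z^{q^j})$. The vector $G=(\Pi,\Pi f_1,\ldots,\Pi f_n)^*$ satisfies $z^sG(z)=C'(z)G(z^q)$, with $C'=\Diag(z^sa,C)$. Comparing coefficients gives
$$G_\nu=\sum_{0\leq j\leq(\nu+s)/q}C'_{\nu+s-qj}\,G_j\, .$$
Put $\nu_r=s+2^r$. If $\nu\leq\nu_{r+1}$, only indices $j\leq\nu_r$ occur in this sum. The coefficients of $C'$ and the vectors $G_0,\ldots,G_{\nu_0}$ are defined over a number field and have a common denominator $\delta_0$. By induction on $r$, for $\nu\leq\nu_r$ the vector $G_\nu$ is defined over this field and $\delta_0^{r+1}G_\nu$ is integral.

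Let $h_r$ be the largest house of an entry of $G_\nu$ for $\nu\leq\nu_r$. Proposition~\ref{prop:forms}(2) gives $h_{r+1}\leq2^{c(r+1)}h_r$, so that $h_r\leq2^{c(r+1)^2}$. We conclude by taking $r=\lceil\log_2(\nu+1)\rceil$.
\end{proof}

\subsection{The multiplicity estimate}

In this subsection we prove Theorem~\ref{thm:mult}. Varieties are affine, irreducible and defined over $\A$. We use the following facts on degrees, for which we refer to \cite{Heintz}.

\begin{itemize}
\item A variety $W$ is the zero set of finitely many polynomials of degree at most $\deg W$.
\item The closure of a linear image of $W$ has degree at most $\deg W$.
\item The degrees of the components of the intersection of $W$ with hypersurfaces of degrees $d_1,\ldots,d_r$ add up to at most $d_1\cdots d_r\deg W$.
\item The degrees of the components of a set defined in $\mathbb A^N$ by polynomials of degree at most $d$ add up to at most $d^N$.
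\end{itemize}

We also use the effective Nullstellensatz \cite{Kol,Jel}: if an ideal $I$ of $\A[X_1,\ldots,X_N]$ is generated by polynomials of degree at most $d$, with $d\geq3$, then $Q^{d^N}\in I$ for every $Q\in\sqrt I$.

Let $\mathcal K$ be the field of Puiseux series over $\A$, which is algebraically closed. For a variety $W\subsetneq\mathbb A^N$, we measure how close $W$ comes to $\g$ by
$$\rho(W)=\sup\{\ord(\bb-\g)\mid\bb\in W(\mathcal K)\}\geq0\, .$$
If $P$ vanishes on $W$, writing $P(\g)=P(\g)-P(\bb)$ shows that
\begin{equation}\label{eq:rho}
\ord P(\g)\geq\rho(W)\, .
\end{equation}
In particular $\rho(W)$ is finite. The first lemma is a converse, of the same nature as the \L ojasiewicz inequality of \cite{JKS}.

\begin{lem}\label{lem:loj}
Let $P_1,\ldots,P_s$ be non-zero polynomials of degree at most $d$, with $d\geq3$. Assume that $\ord P_i(\g)\geq M>0$ for all $i$. Then some component $W$ of their zero set satisfies $M\leq d^{2N}\rho(W)$.
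\end{lem}

\begin{proof}
We first show that on every variety $W\subsetneq\mathbb A^N$ there vanishes a polynomial $Q_W$ with
$$\ord Q_W(\g)\leq\deg(W)\,\rho(W)\, .$$
Choose a linear map $\pi:\mathbb A^N\to\mathbb A^{\dim W}$ which is finite on $W$. Let $\Phi$ be the finite set of points $\bb\in W(\mathcal K)$ with $\pi(\bb)=\pi(\g)$. It does not contain $\g$. Choose a linear form $\lambda$ over $\A$ such that $\ord\lambda(\bb-\g)=\ord(\bb-\g)$ for all $\bb\in\Phi$.

The image of $W$ under $(\pi,\lambda)$ is a hypersurface $\Psi(\bm U,T)=0$, where $\Psi$ is monic in $T$ of degree at most $\deg W$. Every root of $\Psi(\pi(\g),T)$ has the form $\lambda(\bb)$ with $\bb\in\Phi$. So $\Psi(\pi(\g),\lambda(\g))$ is a product of at most $\deg W$ factors $\lambda(\g-\bb)$, and we may take $Q_W=\Psi(\pi,\lambda)$.

The zero set of the $P_i$ contains $\g(0)$. Let $W_1,\ldots,W_r$ be its components. The polynomial $(Q_{W_1}\cdots Q_{W_r})^{d^N}$ lies in the ideal generated by the $P_i$, so
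$$M\leq d^N\sum_j\deg(W_j)\rho(W_j)\leq d^{2N}\max_j\rho(W_j)\, . \qedhere$$
\end{proof}

The second lemma uses the functional equations to move a variety closer to $\g$.

\begin{lem}\label{lem:closer}
There is an integer $c_0\geq3$ with the following property. If $\rho(W)\geq c_0$, there is a variety $W'$ such that $\dim W'\leq\dim W$, $\deg W'\leq c_0\deg W$ and $\rho(W')>\rho(W)$.
\end{lem}

\begin{proof}
Choose polynomials $G_i(\bm U,T)$ such that $G_i$ vanishes at $(\g(z^q),\gamma_i(z))$ but $\partial_TG_i$ does not. Let $L(\bm U)$ be the product of their leading coefficients in $T$. Let $c_1$ bound the orders of $L(\g(z^q))$ and of the series $\partial_TG_i(\g(z^q),\gamma_i(z))$. Write $\rho=\rho(W)$, and take $c_0$ so large that $q(\rho-1)-c_1>\rho$.

Choose $\bb\in W(\mathcal K)$ with $\ord(\bb-\g)\geq\rho-1$. Then $\bb(z^q)$ lies in $W(\mathcal K)$ and agrees with $\g(z^q)$ to order at least $q(\rho-1)>c_1$. Hence $L(\bb(z^q))\neq0$, and the polynomial $p_i(T)=G_i(\bb(z^q),T)$ satisfies
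$$\ord p_i(\gamma_i)\geq q(\rho-1)\qquad\text{and}\qquad\ord p_i'(\gamma_i)\leq c_1\, .$$
The quotient $p_i'/p_i$ is the sum of the $1/(T-\xi)$ over the roots $\xi$ of $p_i$. So $p_i$ has a root $\beta_i'\in\mathcal K$ with $\ord(\beta'_i-\gamma_i)\geq q(\rho-1)-c_1>\rho$.

The point $(\bb(z^q),\bb')$ lies on a component $V$ of the set
$$\{(\bm U,\X)\in W\times\mathbb A^N\mid G_i(\bm U,X_i)=0\text{ for all }i\}\, .$$
The polynomial $L$ does not vanish identically on $V$, and the projection $V\to W$ has finite fibers where $L\neq0$. Thus $\dim V\leq\dim W$. Moreover $\deg V\leq\deg(W)\prod_i\deg G_i$. We let $W'$ be the closure of the second projection of $V$. It contains $\bb'$, so $\rho(W')>\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
We show by induction on $\dim W$ that $\rho(W)\leq(2\deg W)^c$, with $c$ independent of $W$. If $W$ is a point, then $\rho(W)\leq1$ because $\gamma_1=z$.

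Let $\dim W\geq1$. We may assume that $\rho(W)\geq c_0$. Take $W'$ as in Lemma~\ref{lem:closer}. Since $W'\neq W$ and $\dim W'\leq\dim W$, we have $W\not\subseteq W'$. Both varieties are defined by polynomials of degree at most $d=c_0\deg W$. By \eqref{eq:rho}, all these polynomials have order at least $\rho(W)$ at $\g$. Lemma~\ref{lem:loj} gives a component $W''$ of $W\cap W'$ with $\rho(W)\leq d^{2N}\rho(W'')$. As $\dim W''<\dim W$ and $\deg W''\leq d^N$, this completes the induction.

The theorem follows by applying Lemma~\ref{lem:loj} to the single polynomial $P$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:lift}}

\subsection{Counting numbers of bounded size}\label{sec:count}

We need a count whose dependence on the ambient field involves only its degree.

\begin{lem}\label{lem:count}
Let $\LL$ be an extension of degree $r$ of a purely transcendental field $\Q(\x)=\Q(x_1,\ldots,x_u)$, with $u\geq0$. Let $T\geq1$, and let $L_1,\ldots,L_u$ be positive integers. Let $\mathcal X$ be the set of $\eta\in\LL$ which are integral over $\Z[\x]$ and satisfy
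$$|\iota\eta|\leq T\prod_i\max(1,|\iota x_i|)^{L_i}$$
for every field embedding $\iota:\LL\to\C$. Then
$$\log\#\mathcal X\leq r\log(2T+1)\prod_i(uL_i+1)\, .$$
\end{lem}

\begin{proof}
Let $V$ be the $\Q$-span of $\mathcal X$. We first bound its dimension. For $\eta\in V$, let $s_j\in\Q[\x]$ be the $j$-th elementary symmetric function of the $r$ conjugates of $\eta$. The points of $\C^u$ with algebraically independent coordinates are dense, so the growth condition gives $\deg_{x_i}s_j\leq jL_i$.

Let $\mathcal O$ be the integral closure of $\Q[\x]$ in $\LL$. Choose $\bm a\in\Q^u$ such that the localization $\mathcal O_{\bm a}$ is free, of rank $r$, over the local ring of $\Q[\x]$ at $\bm a$. Give $x_i-a_i$ the weight $1/L_i$, and let $I$ be the ideal generated by the monomials in the $x_i-a_i$ of weight greater than $u$. Suppose that $\eta\in V\cap I\mathcal O_{\bm a}$. The matrix of multiplication by $\eta$ then has entries of weighted order greater than $u$, so $s_j$ has weighted order greater than $ju$. The degree bound forces $s_j=0$ for all $j$, and $\eta=0$. Therefore
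$$\dim V\leq\dim_\Q\mathcal O_{\bm a}/I\mathcal O_{\bm a}\leq r\prod_i(uL_i+1)\, .$$

Now let $\|\eta\|$ be the supremum of $|\iota\eta|$ over the embeddings with $|\iota x_i|=1$ for all $i$. Extending each $\iota$ linearly, we get a seminorm on $V\otimes\R$. If $\eta\neq0$ is integral over $\Z[\x]$, its norm is a non-zero element of $\Z[\x]$, whose maximum modulus on the unit torus is at least $1$. Points with algebraically independent coordinates are dense in this torus, so $\|\eta\|\geq1$. Thus the points of $\mathcal X$ lie in a ball of radius $T$ and are at mutual distance at least $1$. Comparing volumes in the associated normed space gives $\#\mathcal X\leq(2T+1)^{\dim V}$.
\end{proof}

Let $\alpha\in\D$, and let $\LL_0\subset\C_p$ be a finitely generated field containing $\alpha$. Let $\Omega$ be its algebraic closure in $\C_p$, and let $\Sigma$ be a finite subset of $\Omega$. We attach a notion of size to these data.

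Choose a transcendence basis $\x=(x_1,\ldots,x_u)$ of $\LL_0$ over $\Q$. If $\alpha$ is transcendental, we take $x_1=\alpha$ and $d_0=1$. Otherwise, we let $d_0$ be a positive integer such that $d_0\alpha$ is an algebraic integer. Choose a non-zero $d\in\Z[\x]$ such that the elements of $d\Sigma$ are integral over $\Z[\x]$. For an embedding $\iota:\Omega\to\C$, we set
$$H(\iota)=c_0\prod_i\max(1,|\iota x_i|)^{c_0}\qquad\text{and}\qquad H_0(\iota)=d_0\max(1,|\iota\alpha|)\, .$$
The integer $c_0$ is chosen so large that $H(\iota)$ bounds $2|\iota d|$ and $|\iota(d\xi)|$, for all $\xi\in\Sigma$ and all $\iota$.

\begin{defi}
For $a,b\in\N$, we let $\B(a,b)$ be the set of $\xi\in\Omega$ such that $\eta=d^ad_0^b\xi$ is integral over $\Z[\x]$ and satisfies $|\iota\eta|\leq H(\iota)^aH_0(\iota)^b$ for all $\iota$.
\end{defi}

The second parameter keeps track of the powers of $\alpha$, which will have much larger exponents than the other numbers.

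\begin{lem}\label{lem:size}
The sets $\B(a,b)$ increase with $a$ and $b$, and have the following properties.
\begin{enumerate}
\item The roots of unity lie in $\B(0,0)$. Moreover $\Sigma\subseteq\B(1,0)$ and $\alpha\in\B(0,1)$.
\item We have $\B(a,b)\B(a',b')\subseteq\B(a+a',b+b')$. A sum of at most $2^j$ elements of $\B(a,b)$ lies in $\B(a+j,b)$.
\item If $\xi^s+\xi_1\xi^{s-1}+\cdots+\xi_s=0$ with $\xi_j\in\B(ja,0)$, then $\xi\in\B(a+1,0)$.
\item There is a constant $c$ such that, for $a\geq1$ and for every finite extension $\LL\subset\Omega$ of $\LL_0$,
$$\log\#(\B(a,b)\cap\LL)\leq c\,[\LL:\LL_0]\,a^u(a+b)\, .$$
\end{enumerate}
\end{lem}

\begin{proof}
Monotonicity, (1) and (2) follow from the definitions and from $2|\iota d|\leq H(\iota)$. In (3), the number $d^a\xi$ is a root of a monic polynomial whose $j$-th coefficient is integral and bounded by $H(\iota)^{ja}$. So it is integral and bounded by $2H(\iota)^a$.

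For (4), we multiply by $d^ad_0^b$ and apply Lemma~\ref{lem:count}. If $\alpha$ is algebraic, we take $L_i=c_0a$ for all $i$, and $\log T\leq c(a+b)$. If $\alpha$ is transcendental, we take $L_1=c_0a+b$, $L_i=c_0a$ for $i\geq2$, and $T=c_0^a$.
\end{proof}

\subsection{The auxiliary function}

We work in homogeneous form, as the lifting theorem will require it. Let $Y=(f_1,\ldots,f_n)^*$ be a non-zero solution of a modular Mahler system. We write $[Y]$ for the family of quotients $f_i/f_j$ with $f_j\neq0$, and we use the same notation for non-zero vectors of numbers. We set
$$t=\tr_\F[Y]\, .$$
We write $A^{-1}=B/b$, where $b\neq0$ and the entries of $B$ lie in $\mathcal Q[z]$.

\begin{prop}\label{prop:key}
Let $\alpha\in\D\setminus\{0\}$. Assume that $Y$ is holomorphic and non-zero at $\alpha$, and that $b(\alpha^{q^j})\neq0$ for all $j\geq0$. Then
\begin{equation}\label{eq:key}
\tr_\Q\bigl(\alpha,\E(\alpha),[Y(\alpha)]\bigr)\geq t+3\, .
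\end{equation}
\end{prop}

\begin{proof}
We number the coordinates so that $f_n$ has least order and so that the power series $h_i=f_i/f_n$, $1\leq i\leq t$, are algebraically independent over $\F$. Then
$$\g=(z,E_2,E_4,E_6,h_1,\ldots,h_t)$$
is a transcendence basis of $\F([Y])$ over $\A$. This field is stable under $\sigma$, so each $\g(z^{q^k})$ is also a transcendence basis. This has two consequences. First, Theorem~\ref{thm:mult} applies to $\g$. Second, the series $h_1(z^{q^k}),\ldots,h_t(z^{q^k})$ are algebraically independent over $\F$.

Let $\Pi$ be given by Proposition~\ref{prop:mod}. We choose $\mathcal G$ and $\K$ as in Section~\ref{sec:twists}, so that the entries of $B$ lie in $\K[z,\mathcal G]$ and the $\Pi f_i$ lie in $\K[[z]]$. Let $\bm\omega$ be a multiple of $Y(\alpha)$ with one coordinate equal to $1$, and let $\LL_0=\K(\alpha,\E(\alpha),\bm\omega)$. We argue by contradiction and assume that
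$$u=\tr_\Q\LL_0\leq t+2\, .$$
We apply Section~\ref{sec:count} to $\LL_0$. The set $\Sigma$ consists of $1/q$, the coordinates of $\E(\alpha)$ and $\bm\omega$, and the algebraic numbers which occur in the equations $(*)$ and in fixed expressions for the entries of $B$.

Let $k$ be large, and set
$$m=q^k,\qquad D=\lceil m^{2/3}\rceil,\qquad R=R_k\, .$$
Let $\LL$ be the field generated over $\LL_0$ by the values of the sections at $\alpha$. Lemma~\ref{lem:sections} gives $[\LL:\LL_0]\leq R\leq m^c$.

\medskip
\noindent\underline{Step 1: sizes of the values.}
Suppose that at some vertex $y$ of $\mathcal T_k$ we have $E_i(y(\alpha))\in\B(ia,0)$ for $i=2,4,6$. Let $y'$ be equal or adjacent to $y$, and let $\phi\in\mathcal G$ have weight $w$. The $j$-th coefficient of the equation $(*)$ takes at $\alpha$ a value in $\B(jwa+c,0)$. Lemma~\ref{lem:size}(3) then gives $\phi(y'(\alpha))\in\B(wa+c+1,0)$. So $a$ grows by a bounded amount along each edge, and we can take $a=1$ at the vertex $z$. Hence the value of every twist lies in $\B(ck,0)$. Since $1/m\in\B(k,0)$, the same is true for every section.

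For $j<k$, the entries of $B(\alpha^{q^j})$ therefore lie in $\B(ck,cq^j)$. They also lie in $\LL$, because $\phi(z^{q^j})$ is a sum of sections. By \eqref{eq:sys} and our assumption on $b$, there is a number $\lambda\neq0$ such that
$$\lambda Y(\alpha^m)=B(\alpha^{q^{k-1}})\cdots B(\alpha^q)B(\alpha)\,\bm\omega\, .$$
The coordinates of this vector lie in $\B(ck^2,cm)\cap\LL$.

\medskip
\noindent\underline{Step 2: construction.}
Let $\mathcal S$ be the family of products of sections given by Lemma~\ref{lem:sections}(2). The exponents of each $s\in\mathcal S$ lie in a single class modulo $m$. So there is an integer $r(s)$, with $0\leq r(s)<m$, such that $z^{r(s)}s\in\K[[z^m]]$. We consider the series
\begin{equation}\label{eq:family}
z^{ml+r(s)}\,s(z)\,\bigl(f_1^{\mu_1}\cdots f_t^{\mu_t}f_n^{D-\mu_1-\cdots-\mu_t}\bigr)(z^m),
\end{equation}
where $s\in\mathcal S$, $0\leq l<D$ and $\mu_1+\cdots+\mu_t\leq D$. They are power series in $z^m$. They are linearly independent over $\A$, since the $h_i(z^m)$ are algebraically independent over $\F$, $z$ is transcendental over $\M$, and the elements of $\mathcal S$ are linearly independent. Their number
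$$S=R\binom{D+3}3\,D\binom{D+t}t$$
satisfies $RD^{t+4}/c\leq S\leq m^c$.

Form the $2^{DS}$ linear combinations of the series \eqref{eq:family} with integer coefficients in $[0,2^D)$. By Step 1, their values at $\alpha$, multiplied by $\lambda^D$, lie in $\B(ck^2D,cmD)\cap\LL$. By Lemma~\ref{lem:size}(4), the logarithm of the number of these values is at most
$$cR\,(k^2D)^{t+2}\,mD=cR\,D^{t+5}\cdot\frac{k^{2t+4}\,m}{D^2}\, .$$
Since $D^2\geq m^{4/3}$, this is less than $DS\log2$ when $k$ is large. Two combinations thus take the same value. Their difference $F_0$ is a non-zero combination of the series \eqref{eq:family}, with integer coefficients of modulus less than $2^D$, and $F_0(\alpha)=0$. We set
$$F(z)=\Pi(z^m)^DF_0(z)=\sum_\nu a_\nu z^\nu\in\K[[z^m]]\, .$$
This series is non-zero, converges on $\D$, and vanishes at $\alpha$.

\medskip
\noindent\underline{Step 3: the order of $F$.}
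We claim that $\nu_0=\ord F$ is at most $m^c$. It suffices to prove this for the power series $F_1=F_0/f_n(z^m)^D$, which is a polynomial in $z$, the twists and the $h_i(z^m)$.

Let $\mathcal P$ be the polynomial ring $\A[\g(z^m)]$. We apply $(*)$ along the tree, now starting from the vertex $z^m$. This shows that the twists, and hence $F_1$, are integral over $\mathcal P$. The path from $z^m$ to $z$ has length $k$, so $[\M_k:\A(\E(z^m))]\leq e^{3k}R$. Therefore $F_1$ has degree at most $me^{3k}R\leq m^c$ over $\Frac(\mathcal P)$.

We grade $\mathcal P$ by giving degree $i$ to $E_i(z^m)$ and degree $1$ to the other variables. Then $|P|=2^{\deg P}$ defines an ultrametric absolute value on $\Frac(\mathcal P)$. Consider any extension of it to the field generated by $z$ and the twists. We have $|z|^m=2$. Since the equations $(*)$ are homogeneous, induction along the tree gives $|\phi(y)|\leq2^w$ for every twist of weight $w$. Hence $|F_1|\leq2^{cD}$ for every such extension.

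It follows that the constant term $P(\g(z^m))$ of the minimal polynomial of $F_1$ is a non-zero element of $\mathcal P$ of degree at most $m^c$. It is a multiple of $F_1$ in $\A[[z]]$. Theorem~\ref{thm:mult} now gives
$$\ord F_1\leq m\ord P(\g(z))\leq m^c,$$
which proves the claim.

\medskip
\noindent\underline{Step 4: non-vanishing.}
As $\ell$ is non-decreasing, the sections and the series $(\Pi f_i)(z^m)$ are moderate with a single constant $\delta$, independent of $k$. Each of the $S$ terms of $F$ is the product of an integer of modulus less than $2^D$, a power of $z$, and at most $cD$ such series. So $\delta^{cD\ell(\nu)}a_\nu$ is an integer of $\K$, and its house is at most $\exp(cD\ell(\nu))$. The field $\K$ does not depend on $k$. Liouville's inequality therefore gives
$$\exp(-cD\ell(\nu))\leq|a_\nu|_p\leq\exp(cD\ell(\nu))\qquad\text{whenever }a_\nu\neq0\, .$$
By Step 3, we have $\ell(\nu_0)\leq ck^2$ and $\ell(\nu_0+jm)\leq ck^2j$ for $j\geq1$. Since $F$ is a series in $z^m$, we obtain
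$$\left|\frac{F(\alpha)}{a_{\nu_0}\alpha^{\nu_0}}-1\right|_p\leq\sum_{j\geq1}\Bigl(\exp(ck^2D)\,|\alpha|_p^m\Bigr)^j\, .$$
The right-hand side tends to $0$, because $k^2D=o(m)$. So $F(\alpha)\neq0$ for large $k$, which contradicts Step 2.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}

For $Y=1$ and $A=1$, Proposition~\ref{prop:key} applies at every point and gives \eqref{eq:nes}. We record three consequences.

\begin{lem}\label{lem:values}
Let $\alpha\in\D\setminus\{0\}$.
\begin{enumerate}
\item Elements of $\A[z,\E]$ without a common factor do not all vanish at $\alpha$.
\item If $g\in\F$ is holomorphic at $\alpha$, then $g(\alpha)$ is algebraic over $\Q(\alpha,\E(\alpha))$.
\item If $\alpha$ is algebraic, evaluation at $\alpha$ is an isomorphism from $\M$ onto a subfield $\M_\alpha$ of $\C_p$. The elements of $\F$ which are holomorphic at $\alpha$ are those of the local ring $\M[z]_{(z-\alpha)}$.
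\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:nes}, the kernel of evaluation on the polynomial ring $\A[z,\E]$ is a prime ideal of height at most one. It is therefore principal, which gives (1). For (2), apply (1) to the coefficients of a primitive equation of $g$ over $\A[z,\E]$.

If $\alpha$ is algebraic, evaluation is injective on $\A[\E]$. It is then injective on the integral extension $\mathcal Q$. So the non-zero elements of $\M$ have neither a zero nor a pole at $\alpha$. The same holds for the elements of $\M[z]$ which are not divisible by $z-\alpha$, and (3) follows.
\end{proof}

\begin{prop}\label{prop:hom}
Inequality \eqref{eq:key} holds at every regular point $\alpha$.
\end{prop}

\begin{proof}
For large $k$, the point $\alpha'=\alpha^{q^k}$ is close enough to $0$ to satisfy the hypotheses of Proposition~\ref{prop:key}. The vectors $Y(\alpha)$ and $Y(\alpha')$ differ by the invertible matrix $A(\alpha)\cdots A(\alpha^{q^{k-1}})$, so $Y(\alpha)\neq0$. By Lemma~\ref{lem:values}(2), the entries of this matrix and of $\E(\alpha')$ are algebraic over $\Q(\alpha,\E(\alpha))$. So \eqref{eq:key} at $\alpha'$ implies \eqref{eq:key} at $\alpha$.
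\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:hom} to $(1,f_1,\ldots,f_n)^*$, which is a solution of the system with matrix $\Diag(1,A)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:eq}]
Let $r=\tr_\F(f_1,\ldots,f_n)$. Since $J=1728E_4^3/(E_4^3-E_6^2)$, the hypothesis gives $\tr_\Q(\alpha,\E(\alpha))\leq3$. By Theorem~\ref{thm:main}, the left-hand side of the formula is at least $r$. Conversely, any $r+1$ of the $f_i$ satisfy a polynomial relation whose coefficients lie in $\A[z,\E]$ and have no common factor. By Lemma~\ref{lem:values}(1), this relation remains non-trivial at $\alpha$.
\end{proof}

\subsection{Lifting the relations}

As in \cite{AF17,Bre}, the passage from transcendence degrees to a lifting theorem depends on controlling algebraic solutions. Here the extension $\F(Y)/\F$ need not be regular, as the example of the theta series in Section~\ref{sec:ex} shows. We shall see that, geometrically, its algebraic part only introduces a root of $z$, and that this is enough.

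\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We may assume that $Y\neq0$. Let $I\subset\F[\X]$ be the ideal generated by the homogeneous relations between the $f_i$. It is the kernel of the map $\X\mapsto TY$ with values in $\A((z))[T]$. So it is prime, and $\F[\X]/I$ has dimension $t+1$.

In this proof we regard $\M$ as an abstract field, and $z$ as an indeterminate over it. Let $I_\alpha\subset\M[\X]$ be the reduction of $I\cap\M[z][\X]$ modulo $z-\alpha$. It has the same Hilbert function as $I$. We will prove that $I_\alpha$ is prime.

\medskip
\noindent\underline{The components of $I$.}
The field $\M$ is algebraic over $\sigma(\M)$. We can thus extend $\sigma$ to an automorphism of $\Fb$ which preserves $\Mb$ and satisfies $\sigma(z^{1/j})=z^{q/j}$ for a compatible system of roots of $z$. We define an automorphism $\tilde\sigma$ of $\Fb[\X]$ by
$$\tilde\sigma P=(\sigma P)(A^{-1}\X),$$
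where $\sigma$ acts on the coefficients. Equation \eqref{eq:sys} gives $\tilde\sigma(I)\subseteq I$. Comparing dimensions in each degree, we see that $\tilde\sigma$ maps $I\Fb[\X]$ onto itself. This ideal is radical, and $\tilde\sigma$ permutes its minimal primes $\mathfrak q_1,\ldots,\mathfrak q_r$.

Let $\F'$ be the smallest extension of $\Mb(z)$ over which all the $\mathfrak q_i$ are defined. It is finite and Galois. Since $A$ is defined over $\Mb(z)$, we have $\F'=\sigma(\F')(z)$. Suppose that $\F'/\Mb(z)$ has $s$ branch points other than $0$ and $\infty$. The same is then true of the Galois extension $\sigma(\F')/\Mb(z^q)$. Above each of these points lie $q$ unramified places of $\Mb(z)$, all of which ramify in $\sigma(\F')(z)$. Hence $s\geq qs$, and $s=0$. It follows that $\F'=\Mb(Z)$, where $Z=z^{1/j}$ for some $j\geq1$. From now on we view the $\mathfrak q_i$ as ideals of $\F'[\X]$.

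The ring $(\F[\X]/I)\otimes_\F\M(Z)$ embeds into the domain $\A((z^{1/j}))[T]$. So $I$ remains prime over $\M(Z)$. Therefore the group $\operatorname{Gal}(\Mb/\M)$, acting trivially on $Z$, permutes the $\mathfrak q_i$ transitively.

\medskip
\noindent\underline{Specialization.}
Let $\beta\in\A^*$, and let $\mathfrak a$ be a homogeneous ideal of $\F'[\X]$. We write $\mathfrak a|_\beta\subseteq\Mb[\X]$ for the ideal obtained by setting $Z=\beta$ in the elements of $\mathfrak a$ whose coefficients have no pole at $\beta$. It has the same Hilbert function as $\mathfrak a$. We say that $\beta$ is \emph{good} if the ideals $\mathfrak q_i|_\beta$ are prime and if
$$(I\F'[\X])|_\beta=\bigcap_i\mathfrak q_i|_\beta\, .$$
Only finitely many $\beta$ are not good. Indeed, a scheme of finite type over a curve whose generic fiber is geometrically integral has geometrically integral fibers outside a finite set \cite[Th\'eor\`eme~9.7.7]{EGA}. Moreover, by generic freeness, the injection of $\F'[\X]/I\F'[\X]$ into $\bigoplus_i\F'[\X]/\mathfrak q_i$ specializes to an injection outside a finite set.

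Assume that $A$ and $A^{-1}$ have no pole at $Z=\beta$, and let $A_\beta$ be the specialization of $A$. The automorphism $P\mapsto(\sigma P)(A_\beta^{-1}\X)$ of $\Mb[\X]$ maps $\mathfrak a|_{\beta^q}$ into $(\tilde\sigma(\mathfrak a)\F'[\X])|_\beta$. The Hilbert functions agree, so it maps the first ideal onto the second. Hence $\beta$ is good if $\beta^q$ is good.

Now choose $\beta$ with $\beta^j=\alpha$. By Lemma~\ref{lem:values}(3) and the regularity of $\alpha$, the previous paragraph applies to every $\beta^{q^k}$. These points are distinct, so one of them is good, and therefore $\beta$ is good. Comparing Hilbert functions once more, we get
$$I_\alpha\Mb[\X]=(I\F'[\X])|_\beta=\bigcap_i\mathfrak q_i|_\beta\, .$$
As $\beta\in\M$, the group $\operatorname{Gal}(\Mb/\M)$ permutes the ideals $\mathfrak q_i|_\beta$ transitively. Thus $I_\alpha=\mathfrak q_1|_\beta\cap\M[\X]$, and this ideal is prime.

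\medskip
\noindent\underline{Conclusion.}
We identify $\M$ with $\M_\alpha$. Let $I'\subset\M[\X]$ be the prime ideal generated by the homogeneous relations between the $f_i(\alpha)$. It contains $I_\alpha$. By Proposition~\ref{prop:hom}, the dimension of $\M[\X]/I'$ is at least $t+1$, which is the dimension of the domain $\M[\X]/I_\alpha$. Hence $I'=I_\alpha$, which is the assertion of the theorem.
\end{proof}

\section{Theta series and Lambert series with automatic coefficients}\label{sec:ex}

In this section we prove Theorem~\ref{thm:ex}. We need a standard criterion for the independence of functions, of the type found in \cite{Kubota} and \cite[Chapter~3]{Nishbook}. We include the proof because our base field is larger.

\begin{lem}\label{lem:ost}
Let $\F_1\subseteq\A((z))$ be a field containing $\A$ and stable under $\sigma$. Let $g_1,\ldots,g_r\in\A((z))\setminus\F_1$ satisfy $g_i=\phi_i+\lambda_i\sigma g_i$, where $\phi_i\in\F_1$ and the $\lambda_i\in\A^*$ are distinct. Then the $g_i$ are algebraically independent over $\F_1$.
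\end{lem}

\begin{proof}
We first note that if a non-zero Laurent series $h$ satisfies $\sigma h=\mu h$ with $\mu\in\A$, then $\mu=1$ and $h$ is constant. This follows by comparing orders.

For $P\in\F_1[\X]$, let $\widetilde P$ be obtained from $\sigma P$ by replacing each $X_i$ with $(X_i-\phi_i)/\lambda_i$. Then $\widetilde P(\bm g)=\sigma(P(\bm g))$. Suppose that the $g_i$ are algebraically dependent. Choose a monic relation $P$ whose leading monomial is least for the graded lexicographic order. By minimality, $\widetilde P$ is a constant multiple of $P$. This property passes to partial derivatives. So there is a polynomial $L=a_0+\sum_ia_iX_i$, of degree exactly one, with $\widetilde L=\mu L$ and $\mu\in\A^*$.

For $i\geq1$ we get $\sigma a_i=\mu\lambda_ia_i$. As the $\lambda_i$ are distinct, exactly one of $a_1,\ldots,a_r$ is non-zero, say $a_i$. Finally $\sigma(L(\bm g))=\mu L(\bm g)$, so $L(\bm g)$ is constant. Hence $g_i\in\F_1$, a contradiction.
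\end{proof}

Let $\theta(z)=\sum_{j\in\Z}z^{j^2}$. Its square is a modular form of weight $1$.

\begin{lem}\label{lem:mellin}
Neither $\Lambda$ nor $\Theta_\lambda$, for a root of unity $\lambda\neq1$, belongs to $\F(\theta)$.
\end{lem}

\begin{proof}
The statement is formal, so we may work over $\C$. We set $z=e^{-x}$ and let $x\to0^+$. By the transformation formulas for $\tau\mapsto-1/\tau$, every element of $\mathcal Q[z,\theta]$ is a polynomial in $x^{-1/2}$ and $e^{-x}$ whose coefficients are convergent power series in $e^{-a/x}$, for some $a>0$. Hence every non-zero element of $\F(\theta)$ has the form
$$e^{a'/x}\bigl(h(x)+O(e^{-a''/x})\bigr),$$
where $a'\in\R$, $a''>0$, and $h$ is a non-zero convergent Laurent series in $x^{1/2}$. If such an element grows at most polynomially in $1/x$, it thus has an asymptotic expansion in powers of $x^{1/2}$. If it also decays exponentially at infinity, its Mellin transform extends meromorphically to $\C$, and all its poles are simple and real.

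Both growth conditions hold for $\Lambda(e^{-x})$ and $\Theta_\lambda(e^{-x})$. Their Mellin transforms are
$$\frac{\Gamma(s)\zeta(s)L(s,\chi)}{1-2^{-s}}\qquad\text{and}\qquad\Gamma(s)\zeta(2s)\,\frac{1-4^{-s}}{1-\lambda4^{-s}}\, .$$
The first has a double pole at $0$, since $\zeta(0)L(0,\chi)=-1/4$. The second has poles at the solutions of $4^s=\lambda$, which are non-zero and purely imaginary, since the Riemann zeta function has no zero on the imaginary axis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
We take $q=4$. The series $\theta(z)\theta(z^4)$ and $\theta(z^4)^2$ are theta series of binary quadratic forms, hence modular forms of weight $1$. So $\psi=\theta(z)/\theta(z^4)$ lies in $\M$, and $\F(\theta)$ is stable under $\sigma$. By Jacobi's product formula, $\psi$ has no zero or pole in $\D$. Using the identity $\theta(z)^2=1+4\sum_{j\geq1}\chi(j)z^j/(1-z^j)$, we find
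\begin{align*}
\theta(z)&=\psi(z)\,\theta(z^4),\\
\Lambda(z)&=\tfrac14\bigl(\theta(z)^2+\theta(z^2)^2-2\bigr)+\Lambda(z^4),\\
\Theta_\lambda(z)&=\tfrac12\bigl(\psi(z)-1\bigr)\,\theta(z^4)+\lambda\,\Theta_\lambda(z^4)\, .
\end{align*}
Let $\lambda_1,\ldots,\lambda_r$ be distinct roots of unity other than $1$. These equations show that $(1,\theta,\Lambda,\Theta_{\lambda_1},\ldots,\Theta_{\lambda_r})^*$ is a solution of a triangular modular Mahler system, for which every non-zero point of $\D$ is regular.

By Lemmas~\ref{lem:ost} and~\ref{lem:mellin}, the coordinates of this vector have transcendence degree $r+1$ over $\F$. By Corollary~\ref{coro:eq}, their values have transcendence degree $r+1$ over $\Q(\alpha,\E(\alpha))$. Since $\theta(\alpha)$ is algebraic over this field, the numbers $\Lambda(\alpha),\Theta_{\lambda_1}(\alpha),\ldots,\Theta_{\lambda_r}(\alpha)$ are algebraically independent over it.
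\end{proof}

\begin{rk}
The two examples in the introduction are obtained as follows. The sum of the $z^{j^2}$ over the $j\geq1$ with $v_2(j)$ even equals $\frac12\Theta_{-1}+\frac14(\theta-1)$. At $\alpha=e^{-2\pi}$ we have $J(\alpha)=1728$ and $\E(\alpha)=\bigl(3/\pi,\,3\Gamma(1/4)^8/(2\pi)^6,\,0\bigr)$, so that $\Q(\alpha,\E(\alpha))$ and $\Q(\pi,e^\pi,\Gamma(1/4))$ have the same algebraic closure.
\end{rk}

\begin{thebibliography}{99}

\bibitem{AF17}
B.~Adamczewski and C.~Faverjon.
\newblock M\'ethode de Mahler: relations lin\'eaires, transcendance et applications aux nombres automatiques.
\newblock {\em Proc. Lond. Math. Soc.}, 115(1):55--90, 2017.

\bibitem{AF26}
B.~Adamczewski and C.~Faverjon.
\newblock Mahler's method in several variables and finite automata.
\newblock {\em Ann. of Math.}, to appear.

\bibitem{AFdis}
B.~Adamczewski and C.~Faverjon.
\newblock Linear disjointness and values of Mahler $M$-functions.
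\newblock arXiv:2611.12396, 2026.

\bibitem{Amou}
M.~Amou.
\newblock Algebraic independence of the values of certain functions at a transcendental number.
\newblock {\em Acta Arith.}, 59:71--82, 1991.

\bibitem{BDGP}
K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain, and G.~Philibert.
\newblock Une preuve de la conjecture de Mahler--Manin.
\newblock {\em Invent. Math.}, 124:1--9, 1996.

\bibitem{Beu}
F.~Beukers.
\newblock A refined version of the Siegel--Shidlovskii theorem.
\newblock {\em Ann. of Math. (2)}, 163(1):369--379, 2006.

\bibitem{Bre}
E.~Brechler.
\newblock Transcendence of multivariate Mahler functions and algebraic relations between their values.
\newblock arXiv:2607.24877, 2026.

\bibitem{DI}
F.~Diamond and J.~Im.
\newblock Modular forms and modular curves.
\newblock In {\em Seminar on Fermat's Last Theorem}, CMS Conf. Proc. 17, pages 39--133. Amer. Math. Soc., 1995.

\bibitem{Dumas}
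P.~Dumas.
\newblock {\em R\'ecurrences mahl\'eriennes, suites automatiques, \'etudes asymptotiques}.
\newblock Th\`ese, Universit\'e de Bordeaux I, 1993.

\bibitem{EGA}
A.~Grothendieck.
\newblock \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 28, 1966.

\bibitem{Heintz}
J.~Heintz.
\newblock Definability and fast quantifier elimination in algebraically closed fields.
\newblock {\em Theoret. Comput. Sci.}, 24:239--277, 1983.

\bibitem{Jel}
Z.~Jelonek.
\newblock On the effective Nullstellensatz.
\newblock {\em Invent. Math.}, 162:1--17, 2005.

\bibitem{JKS}
S.~Ji, J.~Koll\'ar, and B.~Shiffman.
\newblock A global \L ojasiewicz inequality for algebraic varieties.
\newblock {\em Trans. Amer. Math. Soc.}, 329:813--818, 1992.

\bibitem{Kol}
J.~Koll\'ar.
\newblock Sharp effective Nullstellensatz.
\newblock {\em J. Amer. Math. Soc.}, 1:963--975, 1988.

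\bibitem{Kubota}
K.~K. Kubota.
\newblock On the algebraic independence of holomorphic solutions of certain functional equations and their values.
\newblock {\em Math. Ann.}, 227(1):9--50, 1977.

\bibitem{Mah29}
K.~Mahler.
\newblock Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen.
\newblock {\em Math. Ann.}, 101(1):342--366, 1929.

\bibitem{MahDiff}
K.~Mahler.
\newblock On algebraic differential equations satisfied by automorphic functions.
\newblock {\em J. Austral. Math. Soc.}, 10:445--450, 1969.

\bibitem{MahSch}
K.~Mahler.
\newblock Remarks on a paper by W.~Schwarz.
\newblock {\em J. Number Theory}, 1:512--521, 1969.

\bibitem{Nes}
Yu.~V. Nesterenko.
\newblock Modular functions and transcendence questions.
\newblock {\em Sb. Math.}, 187(9):1319--1348, 1996.

\bibitem{Nish82}
Ku. Nishioka.
\newblock On a problem of Mahler for transcendency of function values.
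\newblock {\em J. Austral. Math. Soc. Ser. A}, 33:386--393, 1982.

\bibitem{Nish}
Ku. Nishioka.
\newblock New approach in Mahler's method.
\newblock {\em J. Reine Angew. Math.}, 407:202--219, 1990.

\bibitem{Nishbook}
Ku. Nishioka.
\newblock {\em Mahler functions and transcendence}.
\newblock Lecture Notes in Math. 1631. Springer, 1996.

\bibitem{PhilK}
P.~Philippon.
\newblock Ind\'ependance alg\'ebrique et $K$-fonctions.
\newblock {\em J. Reine Angew. Math.}, 497:1--15, 1998.

\bibitem{Phil}
P.~Philippon.
\newblock Groupes de Galois et nombres automatiques.
\newblock {\em J. Lond. Math. Soc. (2)}, 92(3):596--614, 2015.

\bibitem{Top}
T.~T\"opfer.
\newblock Zero order estimates for functions satisfying generalized functional equations of Mahler type.
\newblock {\em Acta Arith.}, 85:1--12, 1998.

\end{thebibliography}
\end{document}
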